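# Seifert hypersurfaces of 2-knots and rigid families of SU(2)-representations

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n$ we construct a homology 3-sphere which is not a Seifert hypersurface of any smooth 2-knot whose group is generated by $n$ elements. It carries a high-dimensional sphere of irreducible $SU(2)$-representations. All of them extend over the complement of any 2-knot that it bounds, and over any closed definite 4-manifold with small second Betti number that contains it. These statements fail in the topological category. The new ingredient is a quartic invariant on the tangent spaces of $SU(2)$-character varieties which is preserved by homology cobordisms. In our examples it is the squared area element of a convex hypersurface, whose rigidity forces cobordisms to act as the identity.

## 1. Introduction

### 1.1. Seifert hypersurfaces and knot groups

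A closed oriented 3-manifold $Y$ is a *Seifert hypersurface* of a smooth 2-knot $K\subset S^4$ if $K$ bounds a smoothly embedded copy of $Y$ minus an open ball. Put $G(K)=\pi_1(S^4\setminus K)$.

If locally flat embeddings are allowed, every homology sphere is a Seifert hypersurface of the unknot [Fr]. In the smooth category, Taniguchi showed that a Seifert hypersurface can constrain the knot group. For instance, if $K$ bounds $\Sigma(2,3,6n-1)$, then $G(K)$ has irreducible $SU(2)$-representations [T, Corollary 1.9]. This says little about the size of $G(K)$, since these manifolds are bounded by twist-spun trefoils, whose groups have two generators.

We show that a Seifert hypersurface can force the knot group to be arbitrarily large. Let $R^*(Y)$ denote the space of conjugacy classes of irreducible $SU(2)$-representations of $\pi_1(Y)$.

**Theorem 1.1.** *For every $d\ge3$ there are a homology 3-sphere $Y_d$ and a component $V\cong S^d$ of $R^*(Y_d)$ with the following property. If $Y_d$ is a Seifert hypersurface of a smooth 2-knot $K$, then every element of $V$ extends to $G(K)$. Consequently $G(K)$ needs at least $d/3+1$ generators.*

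**Corollary 1.2.** *For every $n$ there is a homology 3-sphere which is not a Seifert hypersurface of any smooth 2-knot whose group is generated by $n$ elements.*

### 1.2. Embeddings of homology spheres into definite 4-manifolds

Theorem 1.1 is a special case of an embedding theorem. Manifolds with $b_2=0$ count as definite.

**Theorem 1.3.** *Let $X$ be a closed connected oriented definite smooth 4-manifold with $2b_2(X)+3\le d$. If $Y_d$ is smoothly embedded in $X$, then every element of $V$ extends to $\pi_1(X)$, and $\pi_1(X)$ needs at least $d/3+1$ generators.*

Thus no class of closed definite 4-manifolds with bounded $b_2$ and bounded rank of $\pi_1$ contains all homology spheres. Topologically, $S^4$ alone does. Some bound on $b_2$ is necessary for our examples (Remark 7.1).

The principle that instantons force flat connections on definite cobordisms goes back to Taubes [Ta], and was made quantitative in [Da], [NST] and [T]. It has been applied to embeddings in homotopy spheres [Mc] and to the homology cobordism group [MNT].

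The closest earlier statement is [T, Theorem 1.14], which asserts that an $S^2$-component of $R^*(\Sigma(2,3,5,7))$ extends over every definite 4-manifold containing it. We do not use that statement. A family of dimension two gives no bound on the rank beyond two.

### 1.3. A fixed point theorem for cobordisms

Cutting $X$ along $Y$ gives a cobordism $W$ from $Y$ to itself. Flat connections on $W$ define a correspondence on $R^*(Y)$, and its fixed points are the representations that extend to $X$. Floer homology controls the homology class of this correspondence. That alone cannot produce many fixed points, as a generic rotation of a sphere shows. We need a pointwise constraint.

Let $E_\rho$ be the flat $\mathbb R^3$-bundle associated with the adjoint action of $\rho$. Call $u\in H^1(\,\cdot\,;E_\rho)$ *unobstructed* if its bracket square vanishes in $H^2(\,\cdot\,;E_\rho)$. Write $u\cdot v\in H^2(\,\cdot\,;\mathbb R)$ for the product given by the inner product of $E_\rho$, and $Q_W$ for the intersection form.

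**Theorem 1.4.** *For every oriented homology sphere $Y$ there is a real-valued function $q_Y(u,v)$ of pairs of unobstructed classes in $H^1(Y;E_\rho)$ with the following property. If $W$ is a cobordism from $Y_1$ to $Y_2$, $\rho$ is a representation of $\pi_1(W)$, and $u,v\in H^1(W;E_\rho)$ are unobstructed, then*
$$q_{Y_2}(u,v)-q_{Y_1}(u,v)=-Q_W(u\cdot v,\,u\cdot v).$$
*In particular, homology cobordisms preserve $q$.*

An *ovaloid* is a closed connected hypersurface in $\mathbb R^{d+1}$ with definite second fundamental form. In Section 4 we construct triples $(Y,V,\theta)$, which we call *marked homology spheres of dimension $d$*. Here $V$ is a component of $R^*(Y)$, and $\theta\colon V\to\mathbb R^{d+1}$ is an embedding onto a real analytic ovaloid such that
$$q_Y(u,v)=|d\theta(u)\wedge d\theta(v)|^2 .$$
Up to translation, $\theta(V)$ can approximate any sufficiently small ovaloid.

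**Theorem 1.5.** *Let $(Y_1,V_1,\theta^1)$ and $(Y_2,V_2,\theta^2)$ be marked homology spheres of dimension $d$. Let $W$ be a definite cobordism from $Y_1$ to $Y_2$ with $2b_2(W)+3\le d$.*

1. *The ovaloids $\theta^1(V_1)$ and $\theta^2(V_2)$ are congruent.*
2. *Suppose that both triples equal $(Y,V,\theta)$ and that $\theta(V)$ has no nontrivial Euclidean symmetry. Then for every $y\in V$ there is a representation of $\pi_1(W)$ whose restrictions to both ends are conjugate to $y$.*

So the Euclidean shape of $\theta(V)$ is a homology cobordism invariant of marked homology spheres. It is not detected by the invariants $\Gamma$ of [Da] and $r_s$ of [NST].

**Corollary 1.6.** *For every $b$ there are infinitely many homology spheres with the same invariants $\Gamma$ and $r_s$ as $\Sigma(2,3,11)$, no two of which are related by a definite cobordism with $b_2\le b$.*

Section 2 collects the gauge theory that we use. Section 3 defines $q_Y$ and proves Theorem 1.4. Section 4 constructs the marked homology spheres, and Section 5 shows that their representations extend over negative definite cobordisms. The main theorems are proved in Section 6. Section 7 discusses their limits.

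## 2. Preliminaries

Manifolds are smooth, connected and oriented. A cobordism from $Y_1$ to $Y_2$ is compact with boundary $-Y_1\sqcup Y_2$, and its ends are always homology spheres. We identify $SU(2)$ with the unit quaternions, and $\mathfrak{su}(2)$ with $\mathbb R^3=\langle\mathbf i,\mathbf j,\mathbf k\rangle$.

### 2.1. The Brieskorn sphere $\Sigma(2,3,11)$

Let $P=\Sigma(2,3,11)$ and $\pi=\pi_1(P)$. By [FS], $P$ has four irreducible flat connections. They are nondegenerate, and their Floer degrees are distinct mod 8 and of the same parity. Hence $H^1(\pi;E_\rho)=0$ for every $\rho$, and the Floer differential vanishes.

Each irreducible representation has dense image. Indeed, its image in $SO(3)$ is perfect and has an element of order 11, and no proper closed subgroup of $SO(3)$ contains such a group.

Orient $P$ so that the map $D_1$, which counts instantons from generators of degree one to the trivial connection, is nonzero [Da, Theorem 6]. Let $\alpha\colon\pi\to SU(2)$ represent the generator of degree one. For a negative definite cobordism $U$ from $P$ to $P$ with $b_1(U)=0$, let $n(U)$ be the signed count of the zero-dimensional moduli space of perturbed ASD connections with both limits $\alpha$.

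**Proposition 2.1.** $n(U)\neq0$.

*Proof.* The cobordism map $C_U$ satisfies $D_1\circ C_U=|H_1(U;\mathbb Z)|\,D_1$ on Floer homology ([Da, §2.2], [NST, Lemma 2.12]). We have $C_U(\alpha)=n(U)\alpha$ and $D_1(\alpha)\ne0$. ∎

### 2.2. Moduli spaces with Morse–Bott limits

A component $V\subset R^*(Y)$ is *Morse–Bott* if it is a closed manifold with $T_yV=H^1(Y;E_y)$ for every $y\in V$.

Let $Z$ be a cobordism from $P$ to $Y$, and attach cylindrical ends. Let $\mathcal M(Z)$ be the moduli space of ASD connections of topological energy zero with limit $\alpha$ on $P$ and some limit in $V$ on $Y$. We allow a small holonomy perturbation supported in a compact part of $Z$. Let $\partial\colon\mathcal M(Z)\to V$ be the limit map.

We use the following case of the gluing theorem for Morse–Bott limits. See [AB], and also [MMR] and [Do, Chapter 4] for the analysis.

**Theorem 2.2.** *Let $V\cong S^d$, $d\ge2$, be a Morse–Bott component of $R^*(Y)$. Let $Z$, from $P$ to $Y$, and $N$, from $Y$ to $P$, be negative definite cobordisms with $b_1=0$. Assume that:*

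- *$N$ has exactly one flat connection $A$ with limit $\alpha$, and $A|_Y\in V$;*
- *$H^1(N;E_A)=0$, and the intersection form on $H_2(N;E_A)$ is negative semidefinite.*

*Then, for small generic perturbations, $\mathcal M(Z)$ is a closed oriented $d$-manifold and $n(Z\cup N)=\pm\deg\partial$. As the perturbation tends to zero, elements of $\mathcal M(Z)$ subconverge, together with their limits, to flat connections.*

We recall why no other contributions occur. On $Z\cup N$, the index from $\alpha$ to $\alpha$ is eight times the topological energy, so the solutions counted by $n(Z\cup N)$ have arbitrarily small energy. The Chern–Simons functionals of $P$ and $Y$ have finitely many critical values mod $\mathbb Z$. Hence neither bubbles nor nonconstant trajectories can split off, even when the neck along $Y$ is stretched. All connections involved are irreducible, because $\alpha$ is.

After stretching the neck, the limit on $N$ is therefore $A$. The cohomological hypotheses say that $A$ is a regular point of a zero-dimensional moduli space whose limit is free to move in $V$. Additivity of the index gives $\dim\mathcal M(Z)=d$, and gluing identifies the solutions on $Z\cup N$ with the fibre $\partial^{-1}(A|_Y)$.

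## 3. The invariant $q_Y$

Let $A$ be a flat connection on an oriented Euclidean $\mathbb R^3$-bundle $E$. For $E$-valued forms, put
$$u\cdot v=\sum_a u_a\wedge v_a,\qquad (u\times v)_c=\sum_{a,b}\epsilon_{abc}\,u_a\wedge v_b .$$
The class of a closed 1-form $u$ is unobstructed exactly when $u\times u$ is $d_A$-exact. The derivative of a smooth path of flat connections is unobstructed, as one sees by differentiating the flatness equation twice. So tangent vectors to smooth families of representations are unobstructed.

**Lemma 3.1.** *For $E$-valued 1-forms $u,v$,*
$$(u\cdot v)\wedge(u\cdot v)=-\tfrac12\,(u\times u)\cdot(v\times v).$$

*Proof.* Since $\sum_c\epsilon_{abc}\epsilon_{dec}=\delta_{ad}\delta_{be}-\delta_{ae}\delta_{bd}$, we have $(u\times u)\cdot(v\times v)=2\sum u_a\wedge u_b\wedge v_a\wedge v_b$. The left side of the identity is $\sum u_a\wedge v_a\wedge u_b\wedge v_b=-\sum u_a\wedge u_b\wedge v_a\wedge v_b$. ∎

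**Definition 3.2.** Let $u,v$ be closed $E$-valued 1-forms on a homology sphere $Y$ which represent unobstructed classes. Choose $\eta$ and $\xi$ with $d\eta=u\cdot v$ and $d_A\xi=u\times u$, and set
$$q_Y(u,v)=\int_Y\Big(\eta\wedge d\eta+\tfrac12\,\xi\cdot(v\times v)\Big).$$

The integral is independent of $\eta$ and $\xi$. Each can only change by a closed form, and both $d\eta$ and $v\times v$ are exact.

*Proof of Theorem 1.4.* Represent the classes by closed forms $u,v$ on $W$, and put $\omega=u\cdot v$. Choose $\xi$ on $W$ with $d_A\xi=u\times u$, and $\eta$ on $W$ with $d\eta=\omega$ near $\partial W$. Then $\omega-d\eta$ is a compactly supported representative of $[\omega]$, so
$$Q_W(\omega,\omega)=\int_W\omega\wedge\omega-\int_{\partial W}\eta\wedge d\eta .$$
Lemma 3.1 gives $\omega\wedge\omega=-\frac12d\big(\xi\cdot(v\times v)\big)$. By Stokes' theorem, $Q_W(\omega,\omega)=q_{Y_1}(u,v)-q_{Y_2}(u,v)$.

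Cohomologous closed forms on $Y$ are the two ends of a closed form on $Y\times I$. Applying the formula there shows that $q_Y$ depends only on cohomology classes. ∎

**Example 3.3.** Consider a family of representations of $\pi_1(T^2)$ sending the generators to $\exp(\theta\nu)$ and $\exp(\theta'\nu)$, where $\nu$ is a unit vector. Locally in the family we may conjugate $\nu$ to $\mathbf i$, and use the connections $-(\theta\,dt_1+\theta'dt_2)\,\mathbf i$. For tangent vectors $u,v$ this gives
$$\langle u\cdot v,[T^2]\rangle=\pm(d\theta\wedge d\theta')(u,v).$$
This is Goldman's symplectic form [G].

## 4. Construction of the marked homology spheres

Fix $d\geq3$. Let $\Gamma_0=\pi_0*\pi_1*\dots*\pi_d$ be a free product of copies of $\pi$. Identify $\pi$ with $\pi_0$, and let $r\colon\Gamma_0\to\pi$ be the identity on each factor. Put
$$\mathcal V=\{\rho\in\operatorname{Hom}(\Gamma_0,SU(2)) : \rho|_{\pi_0}=\alpha\},\qquad x=\alpha\circ r\in\mathcal V .$$
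By Section 2.1, $\mathcal V=\operatorname{Hom}(\pi,SU(2))^d$ is a compact real analytic manifold. Its tangent space at $\rho$ is the space of $E_\rho$-valued cocycles of $\Gamma_0$ vanishing on $\pi_0$. The component containing $x$ is $SO(3)^d$.

### 4.1. Approximation by words

Each $\gamma\in\Gamma_0$ defines an analytic map $\hat\gamma\colon\mathcal V\to SU(2)$ by $\hat\gamma(\rho)=\rho(\gamma)$.

**Lemma 4.1.** *For every smooth $f\colon\mathcal V\to\mathfrak{su}(2)$, the map $\exp f$ is a $C^2$-limit of maps $\hat\gamma$.*

*Proof.* Let $H$ be the closure of $\{\hat\gamma\}$ in the group $C^2(\mathcal V,SU(2))$. Put
$$\mathfrak h=\{f\in C^2(\mathcal V,\mathfrak{su}(2)):\exp(tf)\in H\text{ for all }t\in\mathbb R\}.$$
The Lie product and commutator formulas hold in the Banach algebra $C^2(\mathcal V,\mathbb H)$. They show that $\mathfrak h$ is a closed Lie subalgebra. It is invariant under $\operatorname{Ad}H$.

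Since $\alpha$ has dense image, $H$ and $\mathfrak h$ contain all constant maps. So $\mathfrak h$ is stable under $SO(3)$, and hence under its linear span $\operatorname{End}(\mathbb R^3)$. It follows that $\mathfrak h=\mathcal A\otimes\mathfrak{su}(2)$ for a closed subspace $\mathcal A\subset C^2(\mathcal V)$ containing $1$. The identity $[\phi\mathbf i,\psi\mathbf j]=2\phi\psi\mathbf k$ shows that $\mathcal A$ is an algebra.

By invariance under $\operatorname{Ad}H$, this algebra contains the matrix entries of every $\operatorname{Ad}\hat\gamma$. As $\gamma$ runs over generators, these entries embed $\mathcal V$ in a Euclidean space. The map is injective because $\Gamma_0$ is perfect. Polynomials are $C^2$-dense on a compact submanifold, so $\mathcal A=C^2(\mathcal V)$. ∎

### 4.2. A group whose representations form an ovaloid

Choose $c\in\pi$ with $\alpha(c)\ne\pm1$. Conjugate $\alpha$ so that $\alpha(c)=\exp(\lambda\mathbf i)$ with $\lambda\in J$, where $J$ is the open interval of angles between $0$ and a half turn. Call an ovaloid *small* if its diameter is less than the distance from $\lambda$ to $\partial J$.

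**Proposition 4.2.** *Let $S\subset\mathbb R^{d+1}$ be a small ovaloid. There are $a_0,\dots,a_d\in\Gamma_0$ with $r(a_l)=c$ for all $l$ such that the group*
$$\Gamma=\Gamma_0/\langle\!\langle\,[a_l,a_m]:0\le l<m\le d\,\rangle\!\rangle$$
*has the following properties.*

1. *The set $V\subset\mathcal V$ of representations factoring through $\Gamma$ is an analytic submanifold diffeomorphic to $S^d$. It contains $x$, and $H^1(\Gamma;E_y)=T_yV$ for all $y\in V$.*
2. *On $V$ we have $\hat a_l=\exp(\theta_l\nu)$, with $\nu$ a unit vector. The map $\theta=(\theta_0,\dots,\theta_d)$ is an analytic embedding onto an ovaloid, which can be made arbitrarily $C^2$-close to a translate of $S$.*

*Proof.* Take coordinates $(w,w')\in\mathbb R^{d+1}\times\mathbb R^{2d-1}$ on an open ball in $SO(3)^d$, chosen so that $x$ lies on the sphere $V_0=\{|w|=1,\ w'=0\}$. Restrict $(|w|^2+|w'|^2-1,\,w')$ to a neighbourhood of the unit ball and extend it to $\mathcal V$, keeping the first coordinate positive outside the unit ball. This gives
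$$f=(f_1,\dots,f_d)\colon\mathcal V\to\mathbb R^{2d}=\langle\mathbf j,\mathbf k\rangle^d$$
with regular zero set $V_0$. Put $f_0=0$.

Translate $S$ to pass through $(\lambda,\dots,\lambda)$. Choose a smooth map $\theta^0\colon\mathcal V\to J^{d+1}$ taking $V_0$ diffeomorphically to $S$ and $x$ to $(\lambda,\dots,\lambda)$. After scaling $f$, all the vectors $\theta^0_l\mathbf i+f_l$ have length in $J$.

By Lemma 4.1, choose $a_l$ with $\hat a_l$ $C^2$-close to $\exp(\theta_l^0\mathbf i+f_l)$. Then $\hat a_l(x)=\alpha(r(a_l))$ is close to $\alpha(c)$. Replacing $a_l$ by $a_l\,r(a_l)^{-1}c$ multiplies $\hat a_l$ by a constant close to $1$. So we may assume $r(a_l)=c$, and then $x\in V$.

Write $\hat a_l=\exp\xi_l$, where $\xi_l$ is analytic and $C^2$-close to $\theta^0_l\mathbf i+f_l$. For $1\le l\le d$ put
$$F_l=\xi_l-\frac{\langle\xi_l,\mathbf i\rangle}{\langle\xi_0,\mathbf i\rangle}\,\xi_0\ \in\langle\mathbf j,\mathbf k\rangle .$$
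The map $F=(F_l)$ is $C^2$-close to $f$. So $0$ is a regular value of $F$, and $F^{-1}(0)$ is an analytic submanifold $C^2$-close to $V_0$.

The quaternion $\hat a_0\hat a_l-\hat a_l\hat a_0$ is a positive function times $\xi_0\times F_l$. Cross product with $\xi_0$ is injective on $\langle\mathbf j,\mathbf k\rangle$. Thus the relations $[a_0,a_l]=1$ are equivalent to $F=0$, and their linearizations along $F^{-1}(0)$ are equivalent to $dF=0$. Where $F=0$, all the $\xi_l$ are parallel, so the other relations hold too. Hence $V=F^{-1}(0)$.

Since $H^0(\pi_0;E_\alpha)=H^1(\pi_0;E_\alpha)=0$, each class in $H^1(\Gamma;E_y)$ has a unique representative vanishing on $\pi_0$. Therefore $H^1(\Gamma;E_y)=\ker dF=T_yV$. This proves (1).

For (2), take $\theta_l=|\xi_l|$. Then $\theta|_V$ is $C^2$-close to $\theta^0|_{V_0}$, and being an embedding onto an ovaloid is a $C^2$-open condition. ∎

**Lemma 4.3.** *We can choose $\theta(V)$ to have no nontrivial Euclidean symmetry.*

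*Proof.* Having no symmetry is an open condition on compact sets in the Hausdorff metric. Indeed, symmetries fix the circumcentre, and every nontrivial orthogonal matrix has a power at operator distance at least $1$ from the identity. So if each set in a convergent sequence has a nontrivial symmetry, then so does the limit.

The boundary of a small simplex with distinct edge lengths has no symmetry. Approximate it by an ovaloid $S$, and approximate $S$ by $\theta(V)$. ∎

### 4.3. Two negative definite cobordisms

The map $r$ descends to $\Gamma$.

**Proposition 4.4.** *There are a homology sphere $Y$ and negative definite cobordisms $M$, from $P$ to $Y$, and $N$, from $Y$ to $P$, with the following properties.*

1. *$\pi_1(M)=\Gamma$, with $\pi_1(P)$ included as $\pi_0$, and $\pi_1(Y)\to\Gamma$ is onto.*
2. *$H_2(M;\mathbb Z)$ has an orthogonal basis $\{e_{lm}\}_{l<m}$ of classes of square $-1$. The class $e_{lm}$ is represented by a map of a torus sending the generators to $a_l,a_m$.*
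3. *For every $y\in V$, the intersection form on $H_2(M;E_y)$ is negative definite.*
4. *$M\cup N\cong(P\times I)\,\#\,k\overline{\mathbb{CP}}{}^2$ for some $k$, and $M\subset M\cup N$ induces $r$. The inclusion $P\subset N$ induces an isomorphism of fundamental groups.*

*Proof.* **Step 1: a handlebody with group $\Gamma$.** A Heegaard splitting gives $\pi$ a balanced presentation. So $\Gamma_0$ is obtained from $\pi_0$ by adding $p$ generators and $p$ relators, with a unimodular matrix of exponent sums. Replacing each new generator $s$ by $s\,r(s)^{-1}$, we may assume $r(s)=1$.

Let $M'$ be $P\times I$ with $p$ one-handles, drawn as a dotted unlink $D$ in a ball in $P$. The meridians of $D$ are the new generators, so forgetting $D$ induces $r$.

Represent the $p$ relators and the commutators $[a_l,a_m]$ by a link $L\subset P\setminus D$ with $\ell$ components. Each component is null-homotopic in $P$. After changing crossings of $L$ with itself, we may therefore assume that $L$ is an unlink in $P$ when $D$ is forgotten. Attach 2-handles along $L$ with framing $-1$, and call the result $M^0$.

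Further 2-handles $h_1,\dots,h_p$, attached along the 0-framed meridians of $D$, cancel the 1-handles. They turn $M^0$ into $(P\times I)\#\ell\,\overline{\mathbb{CP}}{}^2$.

By unimodularity, $H_1(M^0)=0$, and $H_2(M^0)$ is freely generated by the commutator handles. Their classes are orthogonal of square $-1$, as one sees in the blown-up product. Thus $M^0$ satisfies (2).

**Step 2: a bound for the twisted form.** Since $H_*(P;E_\alpha)=0$, the group $H_2(M^0;E_y)$ is the kernel of the cellular boundary map
$$(\mathbb R^3)^\ell\to(\mathbb R^3)^p$$
of $(M^0,P)$. The cokernel is $H_1(\Gamma;E_y)$, which has dimension $d$. So the kernels form a vector bundle over the compact space $V$. Hence there is a constant $B$ such that the twisted intersection form satisfies
$$Q^0_y(z,z)\le B|z|^2$$
for all $y\in V$ and all cycles $z=(z_1,\dots,z_\ell)$.

**Step 3: making the form negative.** Let $\mathcal G$ be a finite generating set of $\pi_0$. As $\alpha$ is irreducible, there is $\kappa>0$ with
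$$\sum_{g\in\mathcal G}|w-\operatorname{Ad}\alpha(g)w|^2\ge\kappa|w|^2\qquad(w\in\mathbb R^3).$$
Fix a positive integer $t>B/\kappa$. For each component $L_\mu$ of $L$ and each $g\in\mathcal G$, do the following $t$ times. Add a 2-handle along a new $(-1)$-framed unknot $O$ in a small ball. Then slide $L_\mu$ over $O$ twice, with opposite signs, along bands whose homotopy classes differ by $g$.

Let $L'$ be the resulting framed link. Let $M$ be $M'$ with 2-handles along $L'$, and let $Y$ be its outgoing boundary. Let $N$ consist of the remaining handles, namely all the $O$ and the $h_i$.

The components of $L'$ are homotopic in $M'$ to those of $L$, so $M$ and $M^0$ have the same cellular chain complex over $\mathbb Z[\Gamma]$. The union of $M$ with the handles $O$ is a blow-up of $M^0$. In it, the core of $L'_\mu$ is the chain
$$L_\mu+\sum(1-g)\,O,$$
summed over the unknots used for $L_\mu$.

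With untwisted coefficients the extra terms vanish, so (2) still holds. With coefficients in $E_y$, the exceptional spheres are orthogonal to each other and to $H_2(M^0;E_y)$. Since $y|_{\pi_0}=\alpha$, the form on $H_2(M;E_y)$ is
$$Q^0_y(z,z)-t\sum_\mu\sum_{g\in\mathcal G}|z_\mu-\operatorname{Ad}\alpha(g)z_\mu|^2\le(B-t\kappa)|z|^2 .$$
This proves (3).

**Step 4: the remaining properties.** We have $H_1(M)=0$ and $Q_M$ is unimodular, so $Y$ is a homology sphere. Seen from $Y$, the cobordism $M$ has only 2- and 3-handles, which gives (1).

Handle slides do not change the total manifold. So $M\cup N$ is a blown-up product, and $N$ is negative definite. Seen from $P$, the cobordism $N$ has only 2-handles, so $\pi\to\pi_1(N)$ is onto. This map is injective because its composite with $\pi_1(N)\to\pi_1(M\cup N)$ is an isomorphism. ∎

**Proposition 4.5.** *Restriction to $Y$ identifies $V$ with a Morse–Bott component of $R^*(Y)$. For $u,v\in T_yV$,*
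$$q_Y(u,v)=|d\theta(u)\wedge d\theta(v)|^2 .$$

*Proof.* Use coefficients in $E_y$. By Proposition 4.4(3) and duality, $H^2(M,\partial M)\to H^2(M)$ is injective. So $H^1(M)\to H^1(\partial M)=H^1(Y)$ is onto. It is injective by Proposition 4.4(1). Hence $H^1(Y;E_y)=T_yV$.

Distinct elements of $V$ are not conjugate on $Y$, because $\pi_1(Y)\to\Gamma$ is onto and the centralizer of $\alpha$ is $\pm1$. Near $y$, the space $R^*(Y)$ embeds in $H^1(Y;E_y)$, and $V$ already fills an open subset. So $V$ is a Morse–Bott component.

Now apply Theorem 1.4 to $M$. The classes $u,v$ vanish on $P$. By Proposition 4.4(2) and Example 3.3,
$$q_Y(u,v)=\sum_{l<m}\langle u\cdot v,e_{lm}\rangle^2=\sum_{l<m}(d\theta_l\wedge d\theta_m)(u,v)^2=|d\theta(u)\wedge d\theta(v)|^2 .\qquad∎$$

**Definition 4.6.** A *marked homology sphere of dimension $d$* is a triple $(Y,V,\theta)$ obtained from Propositions 4.2 and 4.4. We let $Y_d$ be one for which $\theta(V)$ has no nontrivial symmetry.

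## 5. Extendability of $SU(2)$-representations

**Proposition 5.1.** *Let $(Y,V,\theta)$ be a marked homology sphere, and let $Z$ be any negative definite cobordism from $P$ to $Y$. For every $y\in V$ there is a representation of $\pi_1(Z)$ which restricts to $\alpha$ on $P$ and to a conjugate of $y$ on $Y$.*

*Proof.* Perform surgery on interior loops representing a basis of $H_1(Z;\mathbb Q)$. This keeps $Z$ negative definite and replaces $\pi_1(Z)$ by a quotient. So we may assume $b_1(Z)=0$.

We check the hypotheses of Theorem 2.2 for the cobordism $N$ of Proposition 4.4. Since $\pi_1(N)=\pi$, there is exactly one flat connection $A$ on $N$ with limit $\alpha$. It restricts to $x\in V$ on $Y$, and $H^1(N;E_A)=H^1(\pi;E_\alpha)=0$.

The map $H_2(N;E_A)\to H_2(M\cup N;E_\alpha)$ preserves intersection forms. Its target is negative definite, because $M\cup N$ is a blown-up product and $H_*(P;E_\alpha)=0$. So the form on $H_2(N;E_A)$ is negative semidefinite.

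Theorem 2.2 and Proposition 2.1 now give $\deg\partial=\pm n(Z\cup N)\ne0$. Thus $y$ is in the image of $\partial$ for all small generic perturbations. Letting the perturbation tend to zero gives the required flat connection. ∎

## 6. Rigidity and proofs of the main theorems

### 6.1. Proof of Theorem 1.5

Reversing both the orientation and the direction of $W$ if necessary, assume that $W$ is negative definite. Put $b=b_2(W)$. Let $M$ and $\Gamma$ be the cobordism and group belonging to $Y_1$, and put $Z=M\cup W$. Let $g_i$ be the Riemannian metric on $V_i$ induced by $\theta^i$.

**Step 1: a smooth branch of the correspondence.** Let $\mathcal R$ be the set of triples
$$(\rho,y,h)\in\operatorname{Hom}(\pi_1Z,SU(2))\times V_2\times SU(2)$$
with $\rho|_P=\alpha$ and $\rho|_{Y_2}=hyh^{-1}$. This is a compact real algebraic set. By Proposition 5.1, it projects onto $V_2$.

A semialgebraic surjection has a semialgebraic section, and such a section is smooth on a dense open set [BCR], [vdD]. So we obtain a smooth family $(\rho_y,y,h_y)\in\mathcal R$ over a dense open subset $\Omega\subset V_2$. The restriction of $\rho_y$ to $\pi_1(M)=\Gamma$ lies in $V_1$. It defines a smooth map $\psi\colon\Omega\to V_1$.

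**Step 2: $\psi$ is a local isometry.** For $u,v\in T_y\Omega$, differentiate $\rho_y|_W$ in the directions $u$ and $v$. The resulting classes are unobstructed. They restrict to $u,v$ on $Y_2$ and to $d\psi(u),d\psi(v)$ on $Y_1$. Let $\omega(u,v)\in H^2(W;\mathbb R)$ be their product. By Theorem 1.4 and Proposition 4.5,
$$|u\wedge v|^2_{g_2}-|u\wedge v|^2_{\psi^*g_1}=-Q_W\big(\omega(u,v),\omega(u,v)\big).\tag{6.1}$$

Choose a $g_2$-orthonormal basis $\epsilon_1,\dots,\epsilon_d$ in which $\psi^*g_1$ is diagonal, with entries $\lambda_k\ge0$. For $u=\epsilon_k$, the left side of (6.1) is the quadratic form
$$v\longmapsto\sum_{m\ne k}(1-\lambda_k\lambda_m)\,v_m^2 .$$
The right side has rank at most $b$, since $\omega(\epsilon_k,\cdot)$ is linear with values in a $b$-dimensional space. So for each $k$ we have $\lambda_k\lambda_m=1$ for all but at most $b$ of the indices $m\ne k$.

Given $k$, pick $m\neq k$ with $\lambda_k\lambda_m=1$. Since $d-2>2b$, there is a third index $n$ with $\lambda_k\lambda_n=\lambda_m\lambda_n=1$. These three equations give $\lambda_k=1$. Hence $\psi^*g_1=g_2$.

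**Step 3: rigidity.** We use the Beez–Killing theorem [KN, Chapter VII, §6]. It states that two isometric immersions of a connected $d$-manifold into $\mathbb R^{d+1}$ differ by a Euclidean isometry, provided that the second fundamental form of one has rank at least three everywhere.

Apply it to $\theta^2$ and $\theta^1\circ\psi$ on a component of $\Omega$. We obtain an isometry $\Phi$ of $\mathbb R^{d+1}$ with $\theta^1\circ\psi=\Phi\circ\theta^2$ on that component. The closed connected analytic hypersurfaces $\Phi(\theta^2(V_2))$ and $\theta^1(V_1)$ then share a nonempty open subset, so they coincide. This proves (1).

In the situation of (2), $\Phi$ is a symmetry of $\theta(V)$, hence the identity. This holds for every component of $\Omega$, so $\psi(y)=y$ on $\Omega$. The set of triples in $\mathcal R$ with $\rho|_\Gamma=y$ is compact, and its projection to $V$ contains the dense set $\Omega$. So it projects onto $V$. Restricting these representations to $W$ proves (2). ∎

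### 6.2. Proof of Theorem 1.3

Suppose first that $Y_d$ does not separate $X$. Cutting along it gives a definite cobordism $W$ from $Y_d$ to itself with $b_2(W)=b_2(X)$. By Theorem 1.5(2), each $y\in V$ comes from a flat connection on $W$ whose restrictions to the two ends are isomorphic to $y$. Gluing the ends gives a flat connection on $X$.

If $Y_d$ separates $X$ into $X_1$ and $X_2$, apply the same theorem to the interior connected sum $W=X_1\#X_2$. Then $y$ extends over both pieces, hence over $X$.

Finally, suppose that $\pi_1(X)$ has $n$ generators. Then $\operatorname{Hom}(\pi_1X,SU(2))$ is a real algebraic set of dimension at most $3n$. Its image under restriction to $Y_d$ contains all conjugates of elements of $V$, and these form a manifold of dimension $d+3$. Hence $3n\ge d+3$. ∎

### 6.3. Proofs of Theorem 1.1 and the corollaries

Surgery on $K$ gives a homology $S^1\times S^3$, denoted $X(K)$, with fundamental group $G(K)$. A Seifert hypersurface of $K$ caps off to a closed submanifold of $X(K)$. Theorem 1.1 therefore follows from Theorem 1.3. Corollary 1.2 follows by taking $d\geq\max(3,3n)$.

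For Corollary 1.6, take $d=2b+3$. By Proposition 4.2, there are infinitely many marked homology spheres of dimension $d$ whose ovaloids have distinct diameters. By Theorem 1.5(1), no two are related by a definite cobordism with $b_2\le b$.

Each of them has negative definite cobordisms both to and from $P$. The invariants $\Gamma$ and $r_s$ are monotone under such cobordisms ([Da, Theorem 3], [NST, Theorem 1.1]). So they agree with those of $P$. ∎

## 7. Remarks and a question

**Remark 7.1.** The hypothesis on $b_2$ in Theorem 1.3 cannot be dropped. Closing up $M\cup N$ embeds $Y_d$ in $(S^1\times P)\#k\overline{\mathbb{CP}}{}^2$, whose fundamental group $\mathbb Z\times\pi$ does not depend on $d$.

**Remark 7.2.** The proof of Theorem 1.1 works for 2-knots in any smooth homology 4-sphere. In that setting $Y_d$ does occur as a Seifert hypersurface: perform surgery on $S^1\times\{\mathrm{pt}\}\subset S^1\times Y_d$.

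We have not decided whether $Y_d$ is a Seifert hypersurface of some 2-knot in $S^4$. Our results leave the following question open.

**Question 7.3.** Is there a homology 3-sphere which is not a Seifert hypersurface of any smooth 2-knot in $S^4$?
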